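\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{itemsep=3pt,topsep=5pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\supp}{supp}
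\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\Alt}{\mathfrak A}

\title{Schwarz lists for rigid local systems\\ and for middle convolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schwarz's problem asks which Fuchsian equations have only algebraic
solutions. We solve it, up to finitely many exceptions, for all rigid
local systems on the punctured projective line with primitive monodromy.
Up to rank-one twists there are exactly two infinite families: the
hypergeometric systems with symmetric monodromy group, and a family built
from finite Heisenberg groups. Both have three singular points. We also
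treat the finite-image problem for middle convolution uniformly in the
input. If an irreducible representation with at least two active
generators and one of its middle convolutions both have finite image,
then both ranks and the number of active generators are bounded by an
absolute constant. This follows from an asymptotically sharp lower bound
for the eigenangles of generators of finite irreducible groups. The
results restrict the algebraic solutions of
Knizhnik--Zamolodchikov-type equations. The proofs use the classification
of finite simple groups, and the exceptional cases are not enumerated.
\end{abstract}

\noindent\textbf{Keywords.} Rigid local systems; middle convolution;
finite monodromy; primitive linear groups; KZ-type equations; algebraic
solutions.

\smallskip
\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 34M35; Secondary 20C15, 20F36, 33C80.

\setcounter{secnumdepth}{3}
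\section{Introduction}

A Fuchsian equation has only algebraic solutions exactly when its
monodromy group is finite. Schwarz listed the Gauss hypergeometric
equations with this property \cite{Schwarz}. Beukers--Heckman extended
the list to the generalized hypergeometric equations \cite{BH}. In the
primitive case they found one infinite family, with symmetric monodromy
groups, and finitely many further cases of rank at most eight. Other
lists are known for Pochhammer equations and Lauricella $F_D$
\cite{Sasaki,CW,Haraoka1994}, and Goursat's equations of rank four are
studied in \cite{RRV}.

These Fuchsian equations are \emph{rigid}: their local monodromies
determine the global monodromy. Katz showed that every irreducible rigid
local system is obtained from rank one by twists and middle convolutions
\cite{Katz}. This produces infinitely many families of equations, and
the lists above cover only a few of them. The closest general result is
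due to Belkale \cite{Belkale}, who bounds the rank of a unitary rigid
local system once the number of punctures and the orders of the local
monodromies are fixed. To our knowledge, no classification of finite
monodromy covering all the families was available.

Middle convolution raises a finite-image problem of its own. It is the
free-group part of the Katz--Long--Moody (KLM) construction of
Hiroe--Negami \cite{HN}, which produces monodromy representations of
Knizhnik--Zamolodchikov (KZ)-type equations. Negami \cite{Negami} fixed
an input with finite image and determined the parameters giving finite
output. For an irreducible input with at least two active generators,
these parameters form a finite, computable set. That result does not say
for which inputs the set is nonempty.

We therefore consider two questions in which the representation varies:
\begin{enumerate}[label=(\arabic*)]
\item Which rigid local systems have finite primitive monodromy?
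\item Which finite-image representations have a finite middle convolution?
\end{enumerate}
We answer the first up to finitely many cases, and we show that the
answer to the second has bounded size.

\paragraph{Method and earlier ideas.}
The model for our argument is the Guralnick--Thompson conjecture on
monodromy groups of covers of small genus \cite{GTh}, whose proof was
completed by Liebeck--Shalev and Frohardt--Magaard \cite{LS99,FM}. There
one combines bounds for fixed-point ratios with the Riemann--Hurwitz
formula. We combine character ratios with Scott's inequality
\cite{Scott} and the signature formula of \cite{Signature}. Sums of
eigenangles, and the distance of a unitary operator from the scalars,
were used to study finite linear groups by Koll\'ar--Larsen \cite{KL} and
Guralnick--Tiep \cite{GTi}. The character bounds themselves are quoted
in Theorem~\ref{thm:cited}. They do not suffice for alternating groups
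acting in small degree. For these we use a nearly orthogonal system of
subspaces, followed by exact cohomology computations. One step of that
analysis, Lemma~\ref{lem:types}, is of the kind studied in
\cite{AZ,GS,NZ}; we prove it directly.

\subsection{Conventions}

\paragraph{Tuples.}
A \emph{tuple} of rank $N$ is a sequence $(g_1,\ldots,g_n)$ in $\GL(U)$,
where $\dim_\C U=N$, such that $g_1\cdots g_n$ is scalar. We write $G$
for the group it generates and $Z$ for the group of scalars in $G$. The
tuple is \emph{finite} or \emph{irreducible} if $G$ is. It is
\emph{primitive} if it is irreducible and $U$ is not a direct sum of two
or more nonzero subspaces permuted by $G$. A \emph{twist} multiplies the
entries by nonzero scalars. Every tuple with finite image in $\PGL(U)$
has a finite twist. An irreducible tuple is \emph{rigid} if
\[
 \sum_{j=1}^n\dim\{A\in\End(U):Ag_j=g_jA\}=(n-2)N^2+2 .
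\]
By \cite[Theorem 1.1.2]{Katz}, this is the usual notion of rigidity.

\paragraph{Spectral notation.}
For finite $G$ we fix an invariant inner product on $U$. The
\emph{eigenangles} of $g\in G$ are the arguments of its eigenvalues
divided by $2\pi$, taken in $[0,1)$ and with multiplicity. Their sum is
$\age(g)$. We put
\[
 \phi(g)=\frac{\tr g}{N},\qquad
 z(g)=\frac{\dim\{A\in\End(U):Ag=gA\}}{N^2}.
\]
The symbol $\avg$ denotes a uniform average, and $1/\infty=0$.

\paragraph{Groups and representations.}
The symmetric and alternating groups are $\Sym_m$ and $\Alt_m$. The
number of letters moved by a permutation $x$ is $\supp(x)$. The
irreducible representation of $\Sym_m$ attached to a partition $\nu$ is
$S^\nu$, and $S^{(m-1,1)}$ is the \emph{standard} one. For a
representation $\rho$ of the free group $F_n=\langle x_1,\ldots,x_n\rangle$,
the generator $x_j$ is \emph{active} if $\rho(x_j)\ne1$. The
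Dettweiler--Reiter middle convolution \cite{DR} is written
$\MC_\lambda(\rho)$, with the conventions of \cite{Negami}.

\subsection{Main results}

\subsubsection{The Schwarz list for rigid local systems}

\begin{maintheorem}
There is an absolute constant $N_0$ with the following property. Let
$(g_1,\ldots,g_n)$ be a finite primitive rigid tuple of rank $N\ge N_0$
with no scalar entry. Then $n=3$, and one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Symmetric type.)} Up to twist, $U$ is the standard
representation of $\Sym_{N+1}$. In some order, the entries are a
transposition, an $(N+1)$-cycle, and a permutation with exactly two
cycles, of coprime lengths.
\item \textup{(Heisenberg type.)} For some $k\in\{3,4,6\}$,
\[
 G/Z\simeq(\Z[\zeta_k]/N)\rtimes\langle\zeta_k\rangle,
 \qquad \zeta_k=e^{2\pi i/k},
\]
and the preimage of $\Z[\zeta_k]/N$ acts irreducibly. The integer $N$ is
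a product of distinct primes inert in $\Z[\zeta_k]$. In some order, the
entries have projective orders $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$,
respectively.
\end{enumerate}
Up to twist and conjugacy, there are only finitely many finite primitive
rigid tuples of rank less than $N_0$ with no scalar entry.
\end{maintheorem}

Both families occur; see Appendix~\ref{sec:examples}. The first is the
family of Beukers--Heckman. In particular, only finitely many finite
primitive rigid tuples have four or more non-scalar entries, up to twist,
conjugacy and deletion of scalar entries.

\subsubsection{Finite images of middle convolution}

\begin{theorem}\label{thm:mc}
There is an absolute constant $N_1$ with the following property. Let
$\rho$ be an irreducible finite-image representation of $F_n$ with at
least two active generators, and let $\lambda\in\C\setminus\{0,1\}$. If
$\MC_\lambda(\rho)$ has finite image, then $\rho$ and $\MC_\lambda(\rho)$
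have rank less than $N_1$, and fewer than $2N_1$ generators are active.
\end{theorem}

No rigidity or primitivity is assumed here.

\subsubsection{An inequality for eigenangles}

\begin{theorem}\label{thm:age}
For every $\varepsilon>0$ there is $N(\varepsilon)$ such that every
finite irreducible tuple of rank $N\ge N(\varepsilon)$ satisfies
\[
 \sum_{j=1}^n\age(g_j)\ge(1-\varepsilon)N .
\]
\end{theorem}

The point is that the product of the entries may be any scalar. If the
product is the identity and $N>1$, then the sum is at least $N$ for every
irreducible unitary tuple. With an arbitrary scalar product, the
inequality fails for unitary tuples generating infinite groups
(Example~\ref{ex:unitary}).

\medskip
Section~\ref{sec:prelim} collects elementary facts on eigenangles and
cohomology. Section~\ref{sec:characters} studies character values of
primitive groups. Theorems~\ref{thm:age} and~\ref{thm:mc} are proved in
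Section~\ref{sec:age}, and the Main Theorem in Section~\ref{sec:rigid}.
Section~\ref{sec:algebraic} gives consequences for algebraic solutions.
Section~\ref{sec:discussion} describes what remains open, and
Appendix~\ref{sec:examples} contains the examples.

\section{Eigenangles, cohomology, and induction}\label{sec:prelim}

\subsection{Spectral measures}
For a probability measure $\mu$ on $\R/\Z$, let $\mean(\mu)$ be the
integral of the fractional part, and let $z(\mu)$ be the sum of the
squares of the masses of its atoms. Under weak convergence, $\mean$ is
lower semicontinuous and $z$ is upper semicontinuous. The
\emph{spectral measure} $\mu_g$ of $g\in G$ is the uniform measure on its
eigenangles. Thus
\[
 \mean(\mu_g)=\age(g)/N,\qquad z(\mu_g)=z(g),\qquad
 \widehat\mu_g(a)=\phi(g^a).
\]
The number $|\widehat\mu(1)|^2$ is the expectation of $\cos2\pi(x-y)$ for
two independent samples $x,y$. Hence
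\begin{equation}\label{eq:z}
 z(\mu)\le\tfrac12\bigl(1+|\widehat\mu(1)|^2\bigr).
\end{equation}
For $e\in\{1,2,\ldots,\infty\}$, call $\mu$ \emph{$e$-periodic} if
$\widehat\mu(a)=0$ for all integers $a\notin e\Z$, where $\infty\Z=\{0\}$.

\begin{lemma}\label{lem:measure}
\begin{enumerate}[label=\textup{(\roman*)}]
\item An $e$-periodic measure satisfies $\mean(\mu)\ge\frac12(1-1/e)$.
It also satisfies $z(\mu)\le(1+|\widehat\mu(e)|^2)/(2e)$ if $e<\infty$,
and $z(\mu)=0$ if $e=\infty$.
\item For every $\varepsilon>0$ there is $\eta>0$ such that, for every
$e\ge1$, the condition $|\widehat\mu(a)|\le\eta$ for all $a\notin e\Z$
implies $\mean(\mu)\ge\frac12(1-\varepsilon)(1-1/e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
An $\infty$-periodic measure is Lebesgue measure. For finite $e$, an
$e$-periodic measure is invariant under translation by $1/e$. Let $\nu$
be its image under multiplication by $e$. Then
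$\mean(\mu)=\frac12(1-1/e)+\mean(\nu)/e$ and $z(\mu)=z(\nu)/e$, so (i)
follows from \eqref{eq:z}.

In (ii) we may assume $e\ge2$. Take counterexamples with $\eta\to0$, and
pass to a subsequence on which the measures converge and $e$ is constant
or tends to infinity. The limit is periodic, and lower semicontinuity
contradicts (i).
\end{proof}

\subsection{Cohomology}
Let $B$ be a compact connected Riemann surface of genus $\gamma$. Let $T$
be a local system with finite monodromy on the complement
$\iota:B^\circ\hookrightarrow B$ of a finite set, with local monodromies
$g_b$. The Euler characteristic formula gives
\begin{equation}\label{eq:h}
 h_B(T):=\dim H^1(B,\iota_*T)
 =(2\gamma-2)\dim T+\sum_b\rank(g_b-1)+2\dim T^{\pi_1(B^\circ)} .
\end{equation}
This number is nonnegative, which is Scott's inequality when $\gamma=0$.
It is additive in $T$ and is preserved by direct image under a branched
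cover. For a transitive permutation representation it is twice the genus
of the corresponding cover.

A finite tuple defines a local system $\End(U)$ on the punctured line.
If the tuple is irreducible, then
\begin{equation}\label{eq:rigid}
 h_{\PP^1}(\End U)=N^2\Bigl(\sum_{j=1}^n\bigl(1-z(g_j)\bigr)-2\Bigr)+2 .
\end{equation}
This is the number of accessory parameters, and it vanishes exactly for
rigid tuples. For a rigid tuple, $h_{\PP^1}$ therefore vanishes on every
$G$-submodule of $\End(U)$.

\subsection{Induced tuples}
\begin{lemma}\label{lem:induced}
For every finite irreducible tuple there are a branched cover
$B\to\PP^1$, of degree $d$ and genus $\gamma$, and a primitive
finite-image local system $U'$ on a punctured $B$, with local monodromies
$g'_b$, such that $N=d\dim U'$ and
\[
 \sum_j\age(g_j)\ge(d-1+\gamma)\dim U'+\sum_{b\in B_0}\age(g'_b).
\]
Here $B_0$ is the set of points at which $g'_b$ is not scalar.
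\end{lemma}
\begin{proof}
Append the scalar $(g_1\cdots g_n)^{-1}$ to obtain a local system on the
punctured line. Write $U=\Ind_H^GU'$ with $U'$ primitive, and let $B$
correspond to $H$. Since $Z\subseteq H$, the cover is unramified over the
appended point, and the local monodromies above that point are scalar.
A cycle of $g_j$ on $G/H$ of length $\ell$ corresponds to a point $b$. It
contributes the eigenangles $(\theta+i)/\ell$, where $0\le i<\ell$ and
$\theta$ runs over the eigenangles of $g'_b$. Their sum is
$\frac12(\ell-1)\dim U'+\age(g'_b)$. By Riemann--Hurwitz, the numbers
$\ell-1$ add up to $2d-2+2\gamma$.
\end{proof}

\section{Character values of primitive groups}\label{sec:characters}

\subsection{Structural inputs}
Throughout this section, $G\subset\GL(U)$ is finite and primitive. By
Clifford's theorem every normal subgroup acts isotypically, so every
abelian normal subgroup lies in $Z$. Let $F$ be the Fitting subgroup of
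$G$. The \emph{components} of $G$ are its subnormal quasisimple
subgroups. They commute with each other and with $F$, and together with
$F$ they generate the generalized Fitting subgroup $F^*$. One has
$C_G(F^*)=Z(F^*)=Z$; see \cite[Section 31]{Aschbacher}.

Each component $L$ acts on $U$ by a multiple of one faithful irreducible
representation. On the product of the components, $\phi$ is the product
of the normalized characters of these representations. We write
$\bar L=L/Z(L)$. The function $|\phi|$ is well defined on $\bar L$.

\begin{theorem}[Results used]\label{thm:cited}
There are absolute constants $c_0>0$ and $0<q<1$ such that the following
hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $L$ be quasisimple of Lie type and sufficiently large, let
$\chi$ be a nontrivial irreducible character, and let $x\in L$ be
noncentral. Then $|\chi(x)|\le\frac{19}{20}\chi(1)$ \cite{Gluck}, and
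$|\chi(x)|\le\chi(1)^{1-c_0\log|x^L|/\log|L|}$ \cite{LT}.
\item For $m\ge5$ and $x\in\Sym_m$, the normalized character of $S^\nu$
at $x$ has modulus at most
$\max(q,\nu_1/m,\nu'_1/m)^{c_0\supp(x)}$, where $\nu'$ is the conjugate
partition \cite{Roichman}.
\item For fixed $\kappa>0$, the dimension of $S^\nu$ is at least
exponential in $m$ if $\nu_1,\nu_1'\le(1-\kappa)m$
\cite[Section 2]{LS04}. So is the degree of a faithful irreducible
character of the double cover $2.\Alt_m$ \cite{Schur}.
\item If $X$ is a conjugation-invariant subset of a nonabelian finite
simple group $\bar L$ and $|X|>1$, then $X^j=\bar L$ for
$j\ge c_0^{-1}\log|\bar L|/\log|X|$ \cite{LS01}. The group $\bar L$ has
at most $|\bar L|^{0.41}$ conjugacy classes \cite{FG}.
\end{enumerate}
\end{theorem}

By the classification of finite simple groups, every sufficiently large
$\bar L$ is alternating or of Lie type.

\begin{definition}\label{def:small}
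Let $0<\kappa\le1/100$. A component $L$ is \emph{$\kappa$-small} if
$L\simeq\Alt_m$ and $L$ acts by a multiple of $S^\nu$, where $\nu_1=m-k$
and $1\le k\le\kappa m$. We call $k$ the \emph{level} of $L$. Note that
$m\ge1/\kappa$.
\end{definition}

We use the commutator $[g,h]=g^{-1}hgh^{-1}$.

\begin{lemma}\label{lem:average}
For $g\in G$ and a normal subgroup $M$ of $G$,
\begin{equation}\label{eq:average}
 |\phi(g)|^2\le\avg_{h\in M}\phi([g,h]).
\end{equation}
In particular, $|\phi(g)|^2\le1/[F:C_F(g)]$.
\end{lemma}
\begin{proof}
Give $\End(U)$ the normalized Hilbert--Schmidt inner product. The right
side of \eqref{eq:average} is the squared norm of the orthogonal
projection of $g$ to the commutant of $M$. This commutant contains the
identity, which proves \eqref{eq:average}.

The second center $Z_2(F)$ commutes with $[F,F]$. Their intersection is
therefore abelian and normal in $G$, so it lies in $Z=Z(F)$. A nontrivial
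normal subgroup of the nilpotent group $F/Z$ meets its center, so
$[F,F]\subseteq Z$. Each $x\in F\setminus Z$ is then conjugate to a
different scalar multiple of itself, and $\phi(x)=0$. Now take $M=F$.
Only those $h$ with $[g,h]\in Z$ contribute. They form a subgroup on
which $h\mapsto[g,h]$ is a character with kernel $C_F(g)$. The average is
$1/[F:C_F(g)]$ if this character is trivial, and zero otherwise.
\end{proof}

\subsection{A gap for non-scalar elements}
\begin{proposition}\label{prop:gap}
For every $\kappa$ there is $c(\kappa)>0$ such that, if $G$ has no
$\kappa$-small component, then $|\phi(g)|\le1-c(\kappa)$ for all
$g\in G\setminus Z$.
\end{proposition}
\begin{proof}
Put $\dist(g)=(2-2|\phi(g)|)^{1/2}$. This is the normalized
Hilbert--Schmidt distance from $g$ to the scalars of modulus one. It is
subadditive and invariant under conjugation and inversion.

A non-scalar $g$ does not centralize $F^*$. If it does not centralize
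$F$, Lemma~\ref{lem:average} gives $|\phi(g)|^2\le1/2$. Otherwise it does
not centralize some component $L$, and we claim that
$\dist(x)\le2\dist(g)$ for some noncentral $x\in L$. If $g$ normalizes
$L$, it acts nontrivially on $\bar L$, and we take $x=[g,h]$ for a
suitable $h\in L$. If not, we take any noncentral $x\in L$. The two
factors $g^{-1}xg$ and $x^{-1}$ of $[g,x]$ then lie in different
components, so $|\phi([g,x])|\le|\phi(x)|$. This proves the claim.

It remains to bound $\dist(x)$ from below. Finitely many groups $L$ may
be disregarded, and Theorem~\ref{thm:cited}(a) covers Lie type. Let
$\bar L=\Alt_m$ with $m$ large. The commutator of $x$ with a suitable
$3$-cycle is a nontrivial permutation moving at most six letters. It lies
in a copy of the simple group $\Alt_7$. Hence $3$-cycles and double
transpositions have distance at most $C\dist(x)$, with $C$ absolute.

If $L=2.\Alt_m$, a lift of a double transposition lies in a quaternion
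group and is conjugate to its negative. Its distance is $\sqrt2$. If
$L=\Alt_m$, it acts through a constituent of some $S^\nu$ with
$\nu_1,\nu_1'<(1-\kappa)m$. The class of $3$-cycles does not split in
$\Alt_m$, so $\phi$ agrees on it with the normalized character of
$S^\nu$. Theorem~\ref{thm:cited}(b) finishes the proof.
\end{proof}

\subsection{Limits of spectral measures}
\begin{lemma}\label{lem:component}
Fix $\kappa$ and $\eta>0$. Let $L$ be a component which is not
$\kappa$-small, and let $\alpha\in\Aut(\bar L)$ satisfy
$[\bar L:C_{\bar L}(\alpha)]\ge|\bar L|^\eta$. Then
$\avg_{h\in\bar L}|\phi(\alpha(h)h^{-1})|$ tends to zero as
$|L|\to\infty$, uniformly in all the data.
\end{lemma}
\begin{proof}
Put $j=\lceil2/(c_0\eta)\rceil$ and $\eta'=1/(2j)$. Let $X$ be the set of
elements of $\bar L$ with fewer than $|\bar L|^{\eta'}$ conjugates. If
$|X|>|\bar L|^{\eta/2}$, then $X^j=\bar L$ by
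Theorem~\ref{thm:cited}(d). Class sizes are submultiplicative, so every
class would have size at most $|\bar L|^{1/2}$. This contradicts the
bound on the number of classes. Hence $|X|\le|\bar L|^{\eta/2}$.

The element $\alpha(h)h^{-1}$ is uniformly distributed on a set of size
at least $|\bar L|^\eta$. It thus lies in $X$ with probability tending
to zero, and it suffices to show that $|\phi|\to0$ uniformly outside $X$.
Let $\chi$ be the irreducible character by which $L$ acts, and put
$D=\chi(1)$. Jordan's theorem gives $D\to\infty$. For Lie type, the
assertion follows from Theorem~\ref{thm:cited}(a), since
$|L|\le|\bar L|^2$.

Let $\bar L=\Alt_m$ and $x\notin X$. Then $\supp(x)\ge\eta'm/2$ for large
$m$, because $x$ has at most $m^{\supp(x)}$ conjugates. Induce the
character $|\chi|^2$ of $\Alt_m$ to a character $\psi$ of $\Sym_m$. Then
$\psi(1)=2D^2$ and $\psi(x)\ge|\chi(x)|^2$. The multiplicity of $S^\nu$ in
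$\psi$ is at most $\dim S^\nu$. Every $S^\nu$ with $\nu_1\ge m-\sqrt m$
occurs in $(\C^m)^{\otimes\lfloor\sqrt m\rfloor}$. Consequently, the
constituents of $\psi$ with $\max(\nu_1,\nu_1')\ge m-\sqrt m$ have total
dimension at most $2m^{2\sqrt m}$. Applying Theorem~\ref{thm:cited}(b) to
the other constituents gives
\[
 |\phi(x)|^2\le\frac{2m^{2\sqrt m}}{D^2}
      +2\bigl(1-m^{-1/2}\bigr)^{c_0\eta'm/2}.
\]
By Theorem~\ref{thm:cited}(c), both terms tend to zero.
\end{proof}

\begin{proposition}[Periodic limits]\label{prop:limit}
Fix $\kappa$ and $n$. Consider a sequence of finite primitive tuples of
length $n$, without $\kappa$-small components, whose ranks tend to
infinity. After passing to a subsequence, the spectral measure of $g_j$
converges to an $e_j$-periodic measure for each $j$, where
$e_j\in\{1,2,\ldots,\infty\}$ and
\[
 \sum_{j=1}^n\Bigl(1-\frac1{e_j}\Bigr)\ge2 .
\]
\end{proposition}
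\begin{proof}
We omit the index of the sequence. We have $[G:Z]\ge N^2\to\infty$. The
group $G/Z$ acts faithfully on $F^*$ and fixes the cyclic group $Z$
pointwise. Hence $[F^*:Z]\to\infty$. After passing to a subsequence, we
are in one of three cases, each of which defines a normal subgroup $M$.
\begin{enumerate}[label=(\alph*)]
\item Some component has order tending to infinity. Let $M$ be the
product of its conjugates.
\item The components have bounded order, and their number tends to
infinity. Let $M$ be their product.
\item The index $[F:Z]$ tends to infinity. Let $M=F$.
\end{enumerate}
For a subset $S\subseteq G$, put
\[
 \delta(S)=\frac{\log[\bar M:C_{\bar M}(S)]}{\log|\bar M|}
 \ \text{ in (a), (b)},\qquad
 \delta(S)=\frac{\log[F:C_F(S)]}{\log[F:Z]}\ \text{ in (c)},
\]
where $\bar M=M/Z(M)$. Then $\delta(S)$ lies in $[0,1]$ and depends only
on the subgroup generated by $S$ and $Z$. It is invariant under
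conjugation, and $\delta(S\cup S')\le\delta(S)+\delta(S')$.

\smallskip\noindent\textit{Step 1: if $H\supseteq Z$ is a normal subgroup
of bounded index, then $\delta(H)\to1$.}
In (a), $H$ eventually contains $M$. In (b), it contains all but a
bounded number of the components. In (c), the group $C_G(H)\cap H$ is
abelian and normal, so it equals $Z$. Hence $[C_F(H):Z]\le[G:H]$.

\smallskip\noindent\textit{Step 2: if $\delta(g)\ge\eta$ for a fixed
$\eta>0$, then $\phi(g)\to0$.}
In (c), this follows from Lemma~\ref{lem:average}. In (a) and (b), bound
\eqref{eq:average} by $\avg_h|\phi([g,h])|$. This average is a product of
factors, each at most one, indexed by the cycles of $g$ on the components
of $M$.

Consider a cycle of length $u\ge2$, whose components act by irreducible
representations of degree $D$. Any $u-1$ of the corresponding coordinates
of $[g,h]$ in $\bar M$ are independent and uniform. The average of
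$|\phi|$ over one component is at most $1/D$, by character orthogonality
and Cauchy--Schwarz. So the factor is at most $D^{-(u-1)}$. A cycle of
length one gives the average considered in Lemma~\ref{lem:component}.

In (a), either $g$ moves a component, or it normalizes all of them and
satisfies the hypothesis of Lemma~\ref{lem:component} on one. In both
situations some factor tends to zero. In (b), the number of components
not centralized by $g$ tends to infinity. Only finitely many groups and
characters occur. Hence there is a fixed $\theta<1$ such that each cycle
of $u$ such components gives a factor at most $\theta^u$. This proves
Step~2.

\smallskip\noindent\textit{Step 3: the limit group.}
The tuple gives a surjection from
$\Pi=\langle x_1,\ldots,x_n\mid x_1\cdots x_n=1\rangle$ to $G/Z$. Pass to
a subsequence on which the spectral measures converge and $\delta(w)$
converges for every $w\in\Pi$. The set
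$\mathcal N=\{w\in\Pi:\delta(w)\to0\}$ is a normal subgroup. If it had
finite index, it would be finitely generated. We would then have
$\delta(\mathcal N)\to0$, contrary to Step~1. So $\Pi/\mathcal N$ is
infinite.

Let $e_j$ be the order of $x_j$ in $\Pi/\mathcal N$. By Step~2,
$\phi(g_j^a)\to0$ for $a\notin e_j\Z$, so the limit measure is
$e_j$-periodic. Finally, the quotient of $\Pi$ by the relations
$x_j^{e_j}=1$ is finite whenever $\sum_j(1-1/e_j)<2$.
\end{proof}

\section{The eigenangle inequality and middle convolution}\label{sec:age}

\subsection{Nearly orthogonal subspaces}
A group with a small component behaves almost like an imprimitive group.

\begin{lemma}\label{lem:frame}
Let $G\subset\GL(U)$ be finite and irreducible. Let
$M=L_1\times\cdots\times L_t$ be a normal subgroup acting isotypically,
whose factors $L_i\simeq\Alt_m$ are permuted transitively by $G$. Suppose
each factor acts by a multiple of $S^\nu$, where $\nu_1=m-k$ and
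$1\le k\le m/100$. Let $Y$ be the set of $t$-tuples of $k$-element
subsets of $[m]=\{1,\ldots,m\}$. For $y\in Y$, let $P_y$ be the
orthogonal projection to the subspace fixed by
$D_y=\prod_i\Alt([m]\setminus y_i)$. Then $G$ acts transitively on $Y$,
the $P_y$ are nonzero, and
\begin{equation}\label{eq:frame}
 \frac{\tr A}{N}=\avg_{y\in Y}\frac{\tr(P_yA)}{\tr P_y}
 \qquad(A\in\End U).
\end{equation}
Moreover, for $g\in G$ with $gy\ne y$,
\begin{equation}\label{eq:overlap}
 \frac{|\tr(P_yg)|}{\tr P_y}\le\frac{k}{m-2k}.
\end{equation}
\end{lemma}
\begin{proof}
Since $\Aut(\Alt_m)=\Sym_m$, the group $G$ permutes the subgroups $D_y$,
and $M$ already does so transitively. Thus $gP_yg^{-1}=P_{gy}$. By Young's
rule, $S^\nu$ has nonzero vectors fixed by $\Alt_{m-k}$, and none fixed
by $\Alt_{m-k+1}$. In particular $P_y\ne0$. Schur's lemma shows that
$\sum_yP_y$ is scalar, which gives \eqref{eq:frame}.

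We claim that $\|P_{y'}P_y\|\le k/(m-2k)$ for $y\ne y'$. Work in a factor
in which the two tuples differ, and let $y,y'$ denote their entries
there. Choose $a\in y\setminus y'$, and put $y_0=y\setminus\{a\}$. Let
$v$ lie in the image of $P_y$. For $b\notin y_0$, let $v_b$ be the image
of $v$ under any element of $\Alt([m]\setminus y_0)$ sending $a$ to $b$.
The sum $\sum_bv_b$ is fixed by $\Alt([m]\setminus y_0)$, so it is zero.
If $b\notin y_0\cup y'$, that element can be chosen to fix $y'$
pointwise, and then $P_{y'}v_b=P_{y'}v$. There are at least $m-2k$ such
$b$, and at most $k$ others. Hence $(m-2k)\|P_{y'}v\|\le k\|v\|$, as
claimed. Now \eqref{eq:overlap} follows from
$\tr(P_yg)=\tr(P_yP_{gy}\,gP_y)$.
\end{proof}

\begin{proposition}\label{prop:small-age}
For every $\varepsilon>0$ there is $\kappa>0$ such that every finite
primitive tuple with a $\kappa$-small component satisfies
$\sum_j\age(g_j)\ge(1-2\varepsilon)N$.
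\end{proposition}
\begin{proof}
Take $\eta$ from Lemma~\ref{lem:measure}(ii), and choose
$\kappa\le\min(\varepsilon,1/100)$ with $\kappa/(1-2\kappa)\le\eta$.
Apply Lemma~\ref{lem:frame} to the product of the conjugates of the
component.

For $g\in G$ and $y\in Y$, let $\mu_y$ be the probability measure with
Fourier coefficients $\tr(P_yg^a)/\tr P_y$. By \eqref{eq:frame},
$\mu_g=\avg_y\mu_y$. Let $\ell(y)$ be the length of the $g$-cycle of $y$.
By \eqref{eq:overlap}, $|\widehat\mu_y(a)|\le\eta$ for
$a\notin\ell(y)\Z$. Therefore
\[
 \frac{\age(g)}N\ge\frac{1-\varepsilon}2\avg_{y}\Bigl(1-\frac1{\ell(y)}\Bigr)
 =\frac{1-\varepsilon}2\cdot\frac{|Y|-\#\{\text{cycles of $g$ on $Y$}\}}{|Y|}.
\]
The $g_j$ act transitively on $Y$ with trivial product. By
Riemann--Hurwitz, the last numerators add up to at least $2|Y|-2$. Since
$|Y|\ge m\ge1/\varepsilon$, the result follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:age}}
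Suppose there are finite irreducible tuples with $N\to\infty$ and
$\sum_j\age(g_j)<(1-\varepsilon)N$. Apply Lemma~\ref{lem:induced}. It
forces $\gamma=0$ and
\[
 \sum_{b\in B_0}\age(g'_b)<(1-\varepsilon d)\dim U' .
\]
Hence $d<1/\varepsilon$, and $\dim U'\to\infty$. As $B$ has genus zero,
suitable local monodromies at the points of $B_0$ form a finite primitive
tuple. We may therefore assume that the original tuples are primitive
and have no scalar entry.

By Proposition~\ref{prop:small-age}, there is a fixed $\kappa$ such that
none of them has a $\kappa$-small component. Proposition~\ref{prop:gap}
gives
\[
 c(\kappa)\le|1-\phi(g_j)|\le2\pi\age(g_j)/N .
\]
So $n$ is bounded, and we may assume it is constant. By
Proposition~\ref{prop:limit} and Lemma~\ref{lem:measure}(i), along a
subsequence we have
\[
 \liminf\sum_j\frac{\age(g_j)}N\ge\frac12\sum_j\Bigl(1-\frac1{e_j}\Bigr)\ge1 .
\]
This is a contradiction.\qed

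\subsection{The signature of the convolved form}
Let $\rho$ be an irreducible finite-image representation of $F_n$ of
rank $N$. Let $\lambda=e^{2\pi il}$ be a root of unity, with $0<l<1$. Put
$g_j=\rho(x_j)$ and $P=g_1\cdots g_n$, and set
\[
 R=\sum_j\rank(g_j-1),\qquad r=\dim\ker(\lambda P-1),\qquad
 s=Nl+\sum_j\age(g_j)-\age(\lambda P).
\]
The output $\MC_\lambda(\rho)$ has rank $R-r$. It preserves a canonical
nondegenerate Hermitian form of signature $(p_+,p_-)=(R-s,\,s-r)$; see
\cite[Theorem 1.1]{Signature} and \cite[Corollary 2.11]{Negami}.

\begin{proposition}\label{prop:signature}
If $N\ge N(\varepsilon)$, then $p_+\ge(1-l-\varepsilon)N$ and
$p_-\ge(l-\varepsilon)N$.
\end{proposition}
\begin{proof}
The tuple $(g_1,\ldots,g_n,(\lambda P)^{-1})$ is finite and irreducible,
with scalar product. So is its complex conjugate. Using
$\age(g)+\age(g^{-1})=\rank(g-1)$, we find
\begin{align*}
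 \sum_j\age(g_j)+\age\bigl((\lambda P)^{-1}\bigr)&=p_-+(1-l)N,\\
 \sum_j\age(g_j^{-1})+\age(\lambda P)&=p_++lN .
\end{align*}
The left sides are the total ages of these two tuples. Apply
Theorem~\ref{thm:age} to each.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mc}]
Put $N_1=\max(2,N(1/7))$. The output is nonzero and irreducible, and
$\lambda$ is a root of unity
\cite[Lemmas 2.2 and 4.1, Proposition 2.7]{Negami}. Galois conjugation
commutes with middle convolution and preserves finiteness. Every root of
unity other than $1$ has a conjugate $e^{2\pi il}$ with
$1/6\le l\le5/6$, so we may assume that $l$ lies in this interval. An
irreducible finite group preserves only one Hermitian form up to a real
factor, and this form is definite. Hence $p_+p_-=0$, and
Proposition~\ref{prop:signature} gives $N<N_1$.

If the output has rank at least two, it has at least two active
generators. Since $\MC_{\lambda^{-1}}\MC_\lambda(\rho)\simeq\rho$
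\cite[Theorem 2.4]{DR}, the same argument applies to the output. Thus
$R-r<N_1$ in all cases. The number of active generators is at most
$R\le(R-r)+N<2N_1$.
\end{proof}

\section{Rigid local systems with finite monodromy}\label{sec:rigid}

\subsection{Groups without a small component}

\begin{proposition}\label{prop:euclid}
For every $\kappa$ there is $c>0$ with the following property. Consider a
finite primitive tuple of rank $N\ge1/c$, with no scalar entry and no
$\kappa$-small component. If $h_{\PP^1}(\End U)\le cN^2$, then the tuple
is of Heisenberg type.
\end{proposition}
\begin{proof}
Take a sequence of counterexamples with $c\to0$. By \eqref{eq:rigid},
$\sum_j(1-z(g_j))\to2$. By \eqref{eq:z} and Proposition~\ref{prop:gap},
each term is at least $c(\kappa)/2$. We may thus assume that $n$ is
constant and apply Proposition~\ref{prop:limit}. Semicontinuity and
Lemma~\ref{lem:measure}(i) give
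\[
 2\ \ge\ \sum_j\Bigl(1-\frac1{e_j}\Bigr)
 +\sum_{e_j<\infty}\frac{1-\lim|\phi(g_j^{e_j})|^2}{2e_j}.
\]
The first sum is at least two. So it equals two, and
$|\phi(g_j^{e_j})|\to1$ whenever $e_j$ is finite. By
Proposition~\ref{prop:gap}, $g_j^{e_j}$ is eventually scalar. Periodicity
shows that $e_j$ is then the projective order of $g_j$, and in particular
$e_j\ge2$. Up to order, $(e_j)$ is therefore one of
\[
 (\infty,\infty),\quad(2,2,\infty),\quad(2,2,2,2),\quad
 (3,3,3),\quad(2,4,4),\quad(2,3,6).
\]

The group $G/Z$ is a quotient of the corresponding Euclidean group
$\Lambda\rtimes\langle\zeta_k\rangle$. Here $\Lambda$ is a lattice and
$k=1,2,2,3,4,6$, respectively. Let $A\supseteq Z$ be the normal subgroup
of $G$ corresponding to $\Lambda$. In the first two cases $A/Z$ is
cyclic. Then $A$ is abelian, so $A=Z$, which is impossible for large $N$.

In the other cases $\Lambda\simeq\Z^2$. The center of $A$ is $Z$, so the
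commutator is a nondegenerate alternating pairing on $A/Z$. The
restriction of $U$ to $A$ is isotypic and $G/A$ is cyclic, so this
restriction is irreducible. Thus $|A/Z|=N^2$ and $A/Z=\Lambda/N\Lambda$.

The group $A/Z$ has no nonzero $G$-stable isotropic subgroup, since its
preimage would be abelian and normal. For $k=2$ every cyclic subgroup is
stable, so this case is excluded. For $k=3,4,6$ we have
$\Lambda=\Z[\zeta_k]$. If $p^2\mid N$, then the $p$-torsion is stable and
isotropic. If $p\mid N$ is split or ramified, then the $p$-torsion
contains a stable line. Hence $N$ is a product of distinct inert primes.
Finally, $\langle\zeta_k\rangle$ acts faithfully on $\Lambda/N\Lambda$
for $N\ge3$. So $G/Z$ is the stated semidirect product, contrary to our
choice of the sequence.
\end{proof}

\subsection{Ramification types}
Consider nontrivial permutations $\sigma_1,\ldots,\sigma_n\in\Sym_m$ with
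product one, generating a group that contains $\Alt_m$. They define a
cover $f:X\to\PP^1$ of degree $m$. Their action on ordered pairs of
distinct letters defines a connected cover $X_2$.

\begin{lemma}\label{lem:types}
There is an absolute constant $m_0$ such that, if $m\ge m_0$ and both $X$
and $X_2$ have genus zero, then $n=3$. In some order, the permutations
are a transposition, an $m$-cycle, and a permutation with two cycles of
coprime lengths.
\end{lemma}
\begin{proof}
The field $\C(X)$ is linearly disjoint from every solvable Galois
extension of $\C(f)$, because $\Alt_m$ is perfect and transitive. We
record a consequence.
\begin{itemize}
\item[$(*)$] No integer $k>1$ divides all cycle lengths of two of the
$\sigma_j$.
\end{itemize}
Indeed, otherwise move the two branch points to $0$ and $\infty$. Since
$X$ has genus zero, $f$ would be a $k$th power in $\C(X)$.

Let $c_j$ be the number of cycles of $\sigma_j$, including fixed points.
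Put $D_j=\sum(a+b-2\gcd(a,b))$, where the sum runs over unordered pairs
of its cycles and $a,b$ are their lengths. The Riemann--Hurwitz formulas
for $X\to\PP^1$ and for the map $X_2\to X$ of degree $m-1$ read
\begin{equation}\label{eq:RH}
 \sum_j(m-c_j)=2m-2,\qquad \sum_jD_j=2m-4 .
\end{equation}

\smallskip\noindent\textit{Step 1: boundedly many exceptional cycles.}
Let $e_j$ be a most frequent cycle length of $\sigma_j$. Call the cycles
of other lengths \emph{exceptional}, and let $u_j$ be their number. For
$a\ne b$ we have $a+b-2\gcd(a,b)\ge(a+b)/3$. Every cycle differs in
length from at least $u_j$ others, so
\begin{equation}\label{eq:D}
 D_j\ge mu_j/3 .
\end{equation}
Thus $\sum_ju_j\le5$. If $u_j=0$, then $m-c_j\ge m/2$, so this happens
for at most three indices. Hence $n\le8$.

Suppose there are counterexamples with $m\to\infty$. We may assume that
$n$ is constant and that each $c_j/m$ converges. Call $j$ \emph{sparse}
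if the limit is zero. For non-sparse $j$, an exceptional cycle of length
$a$ gives $D_j\ge(c_j-u_j)(a+e_j)/3$, and also $e_j\le m/(c_j-u_j)$. So
$e_j$ and the exceptional lengths are bounded, and we may assume they are
constant.

\smallskip\noindent\textit{Step 2: counting.}
Let $s$ be the number of sparse indices and $c$ the sum of their $c_j$.
Summing over the exceptional cycles of the non-sparse $\sigma_j$, with
$a$ the length and $e=e_j$, put
\[
 w=\sum\frac{a+e-2\gcd(a,e)}e,\qquad p=\sum\frac{a-\gcd(a,e)}e .
\]
Then $\sum(1-a/e)=w-2p$, and \eqref{eq:RH} gives
\begin{equation}\label{eq:count}
 s+\sum_{j\text{ non-sparse}}\Bigl(1-\frac1{e_j}\Bigr)=2,\qquad
 c=2-w+2p,\qquad
 \sum_{j\text{ sparse}}D_j=(2-w)m+O(1).
\end{equation}
In particular $w\le2$. If $w=2$, then \eqref{eq:D} shows that the cycles
of each sparse $\sigma_j$ all have the same length.

If $p=0$, then $\sigma_j^{e_j}=1$ for all non-sparse $j$. By the first
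equation in \eqref{eq:count}, the group would be a quotient of a
Euclidean group, and hence solvable. So $p>0$, which gives $c>0$ and
$s\ge1$. There are two possibilities. Either $s=2$ and all non-sparse
$e_j$ equal $1$, or $s=1$, two non-sparse $e_j$ equal $2$, and the others
equal $1$. In both, $p$ is a positive integer and $w=p+o/2$. Here $o$ is
the total number of odd cycles in the non-sparse permutations with
$e_j=2$.

\smallskip\noindent\textit{Step 3: the case $s=2$.}
Here $w=p\in\{1,2\}$ and $c=2+p$. If $p=2$, each sparse permutation has
cycles of equal length, and the numbers of cycles are $(1,3)$ or $(2,2)$.
This contradicts $(*)$. If $p=1$, there is exactly one non-sparse
permutation, and it is a transposition. The sparse ones have one and two
cycles. The two lengths are coprime by $(*)$. This is the asserted type.

\smallskip\noindent\textit{Step 4: the case $s=1$.}
The integer $o$ is even, and it is nonzero by $(*)$. Hence $o=2$, $p=1$,
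$w=2$ and $c=2$. The sparse permutation has two cycles of length $m/2$.
Move its branch point to $\infty$, and move the two branch points with
$e_j=2$ to $\pm1$. The equation $y+y^{-1}=2f$ defines a double cover of
$X$ with $o=2$ branch points, so this cover has genus zero. Every zero
and pole of $y$ has order $m/2$, so $y=y_1^{m/2}$ for some function $y_1$
on it. The extension $\C(y_1)/\C(f)$ is dihedral of degree $m$, whereas
$y_1$ has degree at most two over $\C(X)$. This contradicts linear
disjointness.
\end{proof}

For the rest of this section, put
\[
 V=S^{(m-1,1)},\qquad S=S^{(m-2,2)}\oplus S^{(m-2,1,1)} .
\]
The permutation modules on letters and on ordered pairs of distinct
letters are $\mathbf1\oplus V$ and $\mathbf1\oplus V^{\oplus2}\oplus S$.

\begin{lemma}\label{lem:twist}
Let $m\ge10$. Consider a homomorphism from the fundamental group of a
punctured line to $\Sym_m$ whose nontrivial local monodromies are as in
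Lemma~\ref{lem:types}. Let $T$ be a finite-image local system on the same
punctured line. Assume that $S\otimes T$ has no nonzero invariants and
that $h_{\PP^1}(S\otimes T)=0$. Then $T$ has cyclic monodromy.
\end{lemma}
\begin{proof}
Write $r(g)=\rank(g-1\mid T)$. In the tensor product of a permutation
module with $T$, a cycle of $g$ of length $\ell$ contributes
$(\ell-1)\dim T+r(g^\ell)$ to the rank of $g-1$. Express $S$ as the
virtual module
\[
 (\text{ordered pairs})-2\,(\text{letters})+\mathbf1 .
\]
By Riemann--Hurwitz for the covers $X$ and $X_2$, which have genus zero,
the terms $(\ell-1)\dim T$ add up to $2\dim S\dim T$. So \eqref{eq:h}
gives $h_{\PP^1}(S\otimes T)=\sum_b\Delta_b$, where
\[
 \Delta_b=\sum_{\text{cycles on pairs}}r(g_b^\ell)
 -2\sum_{\text{cycles on letters}}r(g_b^\ell)+r(g_b).
\]
With $g=g_b$, the values are as follows.
\[
\begin{array}{ll}
\text{identity:}&(m^2-3m+1)\,r(g),\\[2pt]
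\text{transposition:}&\bigl((m-2)(m-5)+1\bigr)r(g)+(2m-5)\,r(g^2),\\[2pt]
m\text{-cycle:}&(m-3)\,r(g^m)+r(g),\\[2pt]
\text{cycles of lengths }a<a':&(a-3)\,r(g^a)+(a'-3)\,r(g^{a'})+2r(g^{aa'})+r(g).
\end{array}
\]
Call the last two points $0$ and $\infty$. Then $\Delta_0\ge r(g_0)$.
Since $r(g^a)\le r(g)$, we also have $\Delta_\infty\ge-r(g_\infty)$. The
product relation gives $r(g_\infty)\le\sum_{b\ne\infty}r(g_b)$. Therefore
\[
 0=h_{\PP^1}(S\otimes T)\ge(m-2)(m-5)\sum_{b\ne0,\infty}r(g_b).
\]
So $T$ has trivial local monodromy outside $0$ and $\infty$.
\end{proof}

\subsection{Groups with a small component}

\begin{lemma}\label{lem:kronecker}
If $\nu_1=m-k$ with $1\le k\le m/100$, then $\End(S^\nu)$ contains
$V\oplus S$.
\end{lemma}
\begin{proof}
This is a known Kronecker product computation; compare \cite{Saxl}. The
diagram of $\nu$ has $b\ge2$ removable boxes and $b_2\ge1$ removable
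dominoes. By the branching rule, the commutant of $\Sym_{m-1}$ has
dimension $b$, and the commutant of $\Sym_{m-2}$ is
$M_2(\C)^{\binom b2}\oplus\C^{b_2}$. Under conjugation by the
transposition of the last two letters, the latter has an invariant part
of dimension $b(b-1)+b_2$ and an anti-invariant part of dimension
$b(b-1)$. By Frobenius reciprocity, the multiplicities of $V$,
$S^{(m-2,2)}$ and $S^{(m-2,1,1)}$ are $b-1$, $b(b-2)+b_2$ and $(b-1)^2$.
All three are positive.
\end{proof}

\begin{proposition}\label{prop:symmetric}
Put $\kappa_0=\min(1/100,1/m_0)$. A finite primitive rigid tuple with a
$\kappa_0$-small component and no scalar entry is of symmetric type.
\end{proposition}
\begin{proof}
Let $L=L_1,\ldots,L_t$ be the conjugates of the component. Let $W=S^\nu$
be the representation by which $L$ acts, of level $k$. Put $H=N_G(L)$,
and let $B\to\PP^1$ be the cover of degree $t$ attached to $H$.

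\smallskip\noindent\textit{Step 1: the permutations on $B$.}
The linear span of $L$ in $\End(U)$ is a copy of $\End(W)$. The group $H$
acts on it through the homomorphism $H\to\Aut(L)=\Sym_m$. The trace-zero
parts of the spans of the $L_i$ are linearly independent, and their sum
is $\Ind_H^G\End^0(W)$. Rigidity therefore gives $h_B(\End^0W)=0$. By
Lemma~\ref{lem:kronecker}, $h_B(V)=h_B(S)=0$.

By \eqref{eq:h}, the equality $h_B(V)=0$ excludes genus at least two. In
genus one it would make $V$ unramified, with abelian monodromy. So $B$
has genus zero, and so do the associated covers $X$ and $X_2$. By
Lemma~\ref{lem:types}, the nontrivial local monodromies in $\Sym_m$ are a
transposition $\tau$, an $m$-cycle $\sigma_0$, and a permutation
$\sigma_\infty$ with two cycles of coprime lengths.

\smallskip\noindent\textit{Step 2: the level is one.}
In this step, $\phi$ and $z$ refer to $W$. Let $\beta=(1-\phi(\tau))/2$ be
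the proportion of eigenvalues of $\tau$ equal to $-1$. Then
$1-z(\tau)=2\beta(1-\beta)$. Since $h_B(\End W)=0$, formula
\eqref{eq:rigid} gives
\[
 z(\sigma_0)+z(\sigma_\infty)>2\beta(1-\beta).
\]
The elements $\tau$ and $\sigma_\infty$ generate $\Sym_m$, so they have
no common eigenvector. Every eigenspace of $\sigma_\infty$ therefore has
dimension at most $\beta\dim W$, and $z(\sigma_\infty)\le\beta$. Hence
\begin{equation}\label{eq:beta}
 z(\sigma_0)>\beta(1-2\beta).
\end{equation}

Apply Lemma~\ref{lem:frame} to $\Sym_m$ acting on $W$, and put
$\eta=k/(m-2k)\le1.03\,k/m$. The transposition $\tau$ moves a proportion
$2k(m-k)/(m(m-1))$ of the $k$-sets. If $y$ is disjoint from its support,
then $\tau$ acts trivially on the image of $P_y$; indeed, $W$ contains no
sign representation of $\Sym_{m-k}$. By \eqref{eq:frame} and
\eqref{eq:overlap},
\[
 0.97\,k/m\le(1-\eta)(1-k/m)\,k/m\le\beta\le2k/m\le0.02 .
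\]
Thus the right side of \eqref{eq:beta} is at least $0.9\,k/m$.

A nontrivial power $g$ of $\sigma_0$ fixes no letter. It therefore fixes
a proportion at most $(k-1)/(m-1)\le k/m$ of the $k$-sets. Consequently
$|\phi(g)|\le k/m+\eta$, and
\[
 z(\sigma_0)=\frac1m\sum_{i=0}^{m-1}|\phi(\sigma_0^i)|^2
 \le\frac1m+\frac{5k^2}{m^2}\le\frac{1+0.05\,k}m .
\]
Now \eqref{eq:beta} gives $0.85\,k<1$. So $k=1$ and $W=V$.

\smallskip\noindent\textit{Step 3: $t=1$.}
Suppose $t\ge2$. Put $H_2=H\cap N_G(L_2)$, and use subscripts to indicate
the component on which a module lives. The span of $L_1L_2$ is
$\End(V_1)\otimes\End(V_2)$, which contains the $H_2$-submodule
$S_1\otimes V_2$. Its translates by distinct cosets of $H_2$ have no
common constituent under $L_1\cdots L_t$. Hence $\End(U)$ contains
\[
 \Ind_{H_2}^G(S_1\otimes V_2)=\Ind_H^G(S\otimes T),
 \qquad T=\Ind_{H_2}^HV_2 .
\]
By rigidity, $h_B(S\otimes T)=0$. The group $L_1$ acts trivially on $T$,
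so $S\otimes T$ has no invariants. By Lemma~\ref{lem:twist}, $T$ has
cyclic monodromy. This is impossible, because $L_2$ acts nontrivially on
$T$.

\smallskip\noindent\textit{Step 4: $L$ acts irreducibly.}
Now $H=G$. Write $U=V\otimes U'$, where $U'$ is the multiplicity space of
$L$. The commutant $T=\End(U')$ of $L$ is a $G$-module, and
$\End(U)=\End(V)\otimes T$ contains $S\otimes T$. By
Lemma~\ref{lem:twist}, $G$ acts on $T$ through a cyclic group, generated
by conjugation by one element of $\PGL(U')$. The fixed space of such a
conjugation has dimension at least $\dim U'$. By Schur's lemma, $T^G$ has
dimension one. Hence $U=V$. Each $g_j$ is then a scalar multiple of its
image in $\Sym_m$, and Step~1 shows that the tuple is of symmetric type.
\end{proof}

\subsection{Proof of the Main Theorem}
Take $\kappa_0$ from Proposition~\ref{prop:symmetric}, take the
corresponding $c$ from Proposition~\ref{prop:euclid}, and let
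$N_0\ge1/c$. A tuple with a $\kappa_0$-small component is of symmetric
type. A tuple of rank at least $N_0$ without one is of Heisenberg type.

Now let $N<N_0$. A non-scalar entry satisfies $1-z(g_j)\ge(2N-2)/N^2$, so
\eqref{eq:rigid} gives $n\le N+1$. By Jordan's theorem and primitivity,
$|G/Z|$ is bounded. A finite group has only finitely many irreducible
projective representations. There are thus only finitely many
possibilities for the image of the tuple in $\PGL_N(\C)$, up to
conjugacy.\qed

\section{Algebraic solutions of regular-singular systems}\label{sec:algebraic}

A regular-singular algebraic flat connection has only algebraic
horizontal solutions if and only if its monodromy is finite
\cite{Deligne}. The Main Theorem therefore lists, up to finitely many
projective monodromy representations, the primitive rigid Fuchsian
systems whose solutions are all algebraic.

Let $X_{n+1}$ be the space of ordered tuples $(z_0,\ldots,z_n)$ of
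distinct complex numbers. Its fundamental group is $F_n\rtimes PB_n$,
where $PB_n$ is the pure subgroup of the braid group $B_n$. The subgroup
$F_n$ is the fundamental group of a line on which only $z_0$ varies.

\begin{corollary}\label{cor:kz}
Let $\nabla$ be a regular-singular algebraic flat connection on
$X_{n+1}$, for example a KZ-type system.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose all solutions of $\nabla$ are algebraic. Suppose also that
its restriction to a $z_0$-line is primitive and rigid, with non-scalar
local monodromy at four or more points of $\PP^1$. Then its rank is less
than $N_0$. The projective monodromy of that restriction belongs to a
finite list which does not depend on $n$.
\item Suppose the monodromy of $\nabla$ is the restriction of the KLM
output of a finite-image representation $\rho$ of $F_n\rtimes B_n$, at
any parameter $\lambda\ne0,1$. If $\rho|_{F_n}$ has an irreducible
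constituent of rank at least $N_1$, then $\nabla$ has a transcendental
solution.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) follows from the Main Theorem, since both infinite families have
three entries. In (ii), the KLM output restricts to
$\MC_\lambda(\rho|_{F_n})$ on $F_n$ \cite{HN,Negami}. This contains the
middle convolution of each constituent. A constituent of rank at least
two has at least two active generators, so Theorem~\ref{thm:mc} applies.
\end{proof}

Without primitivity we obtain an analogue of the Guralnick--Thompson
conjecture.

\begin{corollary}\label{cor:factors}
Only finitely many nonabelian simple groups, other than alternating
groups, occur as composition factors of finite monodromy groups of
irreducible rigid local systems on the punctured projective line.
\end{corollary}
\begin{proof}
Write the local system as the direct image of a primitive local system
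$U'$ under a cover $B\to\PP^1$. The direct image of $\End(U')$ is a
summand of $\End(U)$, so $h_B(\End U')=0$. Hence $B$ has genus zero and
$U'$ is rigid. The kernel of the permutation monodromy of the cover is a
subdirect product of copies of a normal subgroup of the monodromy group
of $U'$. Every composition factor therefore comes from the cover or from
$U'$. Apply \cite{FM} to the cover and the Main Theorem to $U'$.
\end{proof}

\section{Discussion}\label{sec:discussion}

The constants $N_0$ and $N_1$ come from limiting arguments, and we have
not computed them. The hypergeometric equations with monodromy the Weyl
group of $E_8$ \cite{BH} show that $N_0>8$. Enumerating the exceptional
cases would require explicit character bounds and a separate analysis of
small groups.

For imprimitive rigid local systems, the proof of
Corollary~\ref{cor:factors} reduces the problem to direct images of
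primitive ones under rational functions. We have not determined which
rational functions preserve rigidity.

Theorem~\ref{thm:mc} concerns the image of the free group. For finite
input, this decides finiteness of the full KLM image
\cite[Corollary 3.6]{Negami}. The image of the braid subgroup alone can
be finite when the free image is not, and our results do not classify
the inputs for which this happens.

\appendix

\section{Examples}\label{sec:examples}

\begin{example}[The symmetric family]\label{ex:symmetric}
\noindent\textbf{Related results:} Main Theorem (i); Theorem~\ref{thm:age}.

Let $m\ge5$, and let $1\le a<m$ be prime to $m$. The cycle
$(1\,2\cdots m)$ and the transposition $(1\ \ a{+}1)$ generate $\Sym_m$.
Their product has cycles of lengths $a$ and $m-a$. Complete them to a
triple with product one, acting on the standard representation of rank
$N=m-1$. The centralizers have dimensions $N$, $(N-1)^2+1$ and $N$, so the
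triple is rigid. It is primitive, because $\Alt_m$ acts irreducibly and
has no proper subgroup of index less than $m$. Its ages are
$(m-1)/2$, $1/2$ and $(m-2)/2$, with sum $N$. So the constant $1$ in
Theorem~\ref{thm:age} is optimal.
\end{example}

\begin{example}[The Heisenberg family]\label{ex:heisenberg}
\noindent\textbf{Related results:} Main Theorem (ii); Proposition~\ref{prop:euclid}.

Let $k\in\{3,4,6\}$, and let $N\ge3$ be a product of distinct primes
inert in $\Z[\zeta_k]$. Put $A=\Z[\zeta_k]/N$, and choose a nondegenerate
alternating pairing on $A$ with values in the $N$th roots of unity. It
defines an irreducible projective representation $U$ of $A$ of rank $N$.
Multiplication by $\zeta_k$ preserves the pairing, so it is induced by
some $u\in\PGL(U)$. The element $u^k$ centralizes $A$, so it lies in $A$.
It is fixed by $\zeta_k$, so it is trivial. Thus $U$ is a projective
representation of $A\rtimes\langle\zeta_k\rangle$. The standard
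generators of the triangle group $\Z[\zeta_k]\rtimes\langle\zeta_k\rangle$
lift to a finite triple.

Pull $\End(U)$ back to the elliptic curve that is the corresponding
cyclic cover of $\PP^1$ of degree $k$. The trace-zero part becomes a sum
of nontrivial unramified characters, which have no first cohomology.
Hence the triple is rigid. A system of imprimitivity would give a stable
commutative subalgebra of $\End(U)$ of dimension greater than one, and
hence a nonzero stable isotropic subgroup of $A$. Every nonzero stable
subgroup contains the full $p$-torsion for some $p\mid N$, which is not
isotropic. So the triple is primitive. For $N=3$ and $k=4$ one obtains
the classical primitive subgroup of $\PGL_3(\C)$ of order $36$.
\end{example}

\begin{example}[Finiteness is necessary]\label{ex:unitary}
\noindent\textbf{Related results:} Theorem~\ref{thm:age}.

Take Hermitian matrices $A_1,A_2$ with eigenvalues in $(0,1)$ and no
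common invariant subspace other than $0$ and $U$. For small $t>0$, put
\[
 g_1=e^{2\pi itA_1},\qquad g_2=e^{2\pi itA_2},\qquad
 g_3=e^{4\pi it}(g_1g_2)^{-1}.
\]
This is an irreducible unitary tuple with scalar product. Its total age
is $2tN$, which is arbitrarily small compared with $N$.
\end{example}

\end{document}
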